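\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=3.5cm,bottom=3.5cm,left=2.8cm,right=2.8cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\wick}[1]{\,{:}#1{:}\,}

\begin{document}
\title{Exponential relaxation for the hyperbolic $P(\Phi)_2$ model\\ in finite and infinite volume}
\author{Claude}
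\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the hyperbolic $P(\Phi)_2$ model, i.e.\ the Wick renormalized damped wave equation with space-time white noise on a two-dimensional torus, converges exponentially fast to equilibrium in $L^2$ of its Gibbs measure. This holds for every polynomial that is bounded below and for every friction. The relaxation time is bounded from both sides in terms of the Poincar\'e constant of the Gibbs measure, with factors that do not depend on the size of the torus. Hence the rate is uniform in the volume for every polynomial at weak coupling, and for the $\Phi^4_2$ model exactly when the susceptibility is bounded. The proof uses a modified entropy method. Renormalization destroys every lower bound on the Hessian of the potential, and we replace such a bound by a state-dependent matrix whose contribution is absorbed by second derivatives.
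\end{abstract}
{\small\noindent\textbf{Keywords:} Stochastic wave equation, canonical stochastic quantization, kinetic Fokker-Planck equation, hypocoercivity, Lyapunov functional, Poincar\'e inequality.\\
\textbf{2020 Mathematics Subject Classification:} 60H15, 35L71, 35Q84, 37A25, 81S20.}
\tableofcontents

\section{Introduction}

We study the relaxation to equilibrium of the damped stochastic wave equation
\begin{equation}\label{SNLW}
\partial_t^2\phi+\nu\partial_t\phi+(1-\Delta)\phi+g\wick{P'(\phi)}=\sqrt{2\nu}\,\xi,\qquad x\in\T_L:=(\R/L\mathbb Z)^2,\ t>0 .
\end{equation}
Here $\xi$ is space-time white noise, $\nu>0$ is the friction, $g>0$ is a coupling constant, $P$ is a polynomial that is bounded below, and the colons denote Wick ordering. With $v=\partial_t\phi$, this is the Langevin equation in infinite dimensions
\[
d\phi=v\,dt,\qquad dv=-\nu v\,dt-\nabla V(\phi)\,dt+\sqrt{2\nu}\,dB_t,\qquad V(\phi)=\tfrac12\|\phi\|_{H^1}^2+g\int_{\T_L}\wick{P(\phi)}dx .
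\]
Its steady state is the product of the $P(\Phi)_2$ measure of Euclidean field theory \cite{Simon} and white noise in $v$. Equation \eqref{SNLW} is called the \emph{hyperbolic $P(\Phi)_2$ model}, or the canonical stochastic quantization of that measure \cite{RSS}.

Local solutions were constructed by Gubinelli, Koch and Oh \cite{GKO}. Almost sure global existence and the invariance of the Gibbs measure were proved in \cite{GKOT} on the torus, in \cite{ORT} on compact surfaces, and in \cite{OTWZ} on the plane. Less is known about large times. In one space dimension, where no renormalization is needed, Tolomeo \cite{To1} proved unique ergodicity for the cubic equation, and Seong \cite{Seong} obtained an exponential rate for the sine-Gordon equation. In two dimensions, Tolomeo \cite{To2} proved that the Gibbs measure on the torus is ergodic. His argument gives no rate. To our knowledge, it has remained open whether \eqref{SNLW} relaxes exponentially, even on a fixed torus. For the parabolic counterpart of \eqref{SNLW} the answer is known: Tsatsoulis and Weber \cite{TW} proved a spectral gap on the torus, and for quartic $P$, Bauerschmidt and Dagallier \cite{BD} proved a logarithmic Sobolev inequality that is uniform in the volume as long as the susceptibility is bounded.

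In finite dimensions, exponential convergence of Langevin dynamics follows from hypocoercivity \cite{Vil,DMS}. Besides a Poincar\'e inequality, these methods need a condition on the Hessian of $V$. A bound $\nabla^2V\ge-aI$ gives rates that do not depend on the dimension \cite{CLW,BFLS,FLL}; see \cite{Lu} for entropy decay with convex $V$, and \cite{EG} for regular potentials in infinite dimensions. Wick ordering is incompatible with such a bound. If \eqref{SNLW} is truncated at frequency $N$ and $P$ has degree $2k\geq4$, then evaluating the Hessian at constant fields shows that $a$ must grow like $(\log N)^{k-1}$. The resulting rate vanishes as $N\to\infty$.

Our argument has a parallel in the modified entropy method of Arnold and Toshpulatov \cite{AT}. They let the weight matrix of their Lyapunov functional depend on the state, through the shifted Hessian $\nabla^2V(x)+aI$. The terms created by this dependence are absorbed, by means of a matrix inequality, into a second-order term with a good sign. In our setting, the shift itself depends on the state. The constant $aI$ is replaced by a matrix $M(\phi)$ which measures, in each unit region of the torus, how far the Hessian is from being positive. We then show that $M(\phi)$ is absorbed by second derivatives, up to a constant that depends neither on $N$ nor on $L$. Combined with the functional of \cite{DMS}, this gives exponential decay for \eqref{SNLW} together with the dependence of the rate on the volume.

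Section 2 contains the results and two examples. Section 3 presents the method in finite dimensions. The matrix $M$ is constructed and estimated in Section 4, which is the core of the paper. In Section 5 we remove the cutoff and prove the main results.

\section{Main results}

\begin{assumption}\label{A:P}
$P$ is a real polynomial of degree $2k\ge4$ with positive leading coefficient. Moreover $g\in(0,1]$, $\nu>0$ and $L\ge1$.
\end{assumption}
Since $P$ is arbitrary, $g\le1$ is no restriction. Constants $c,C>0$ depend only on $P$, while $C_L$ may also depend on $L$ and $g$. None of them depends on the cutoff $N$.

Let $A:=1-\Delta$, and let $\gamma$ be the centered Gaussian measure with covariance $A^{-1}$ on $\T_L$. Let $(e_\ell)$ be the real orthonormal Fourier basis of $L^2(\T_L)$ and $\phi_\ell:=\langle\phi,e_\ell\rangle$. We write $E_N$ for the span of the modes with frequency $|\ell|\le N$, $\Pi_N$ for the projection onto $E_N$, and $\cF_N$ for the $\sigma$-algebra generated by $\Pi_N$. Gradients with respect to $\phi$, and their norms $|\cdot|$, refer to the scalar product of $L^2(\T_L)$.

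For $\phi\in E_N$, the Wick power $\wick{\phi^j}$ is the $j$-th Hermite polynomial of $\phi$ with variance $\gamma\big((\Pi_N\phi(0))^2\big)$. For every polynomial $Q$ and all $X,w\in E_N$ we have
\begin{equation}\label{binom}
\wick{Q(X+w)}=Q(w)+\sum_{j\ge1}\frac1{j!}\wick{X^j}Q^{(j)}(w).
\end{equation}
We set
\[
U_N(\phi):=g\int_{\T_L}\wick{P(\Pi_N\phi)}dx,\qquad R_N:=\frac{e^{-U_N}}{\gamma(e^{-U_N})},\qquad \mu_N:=R_N\gamma .
\]
The marginal of $\mu_N$ on $E_N$ is proportional to $e^{-V_N}d\phi$, where $V_N:=\frac12\|\phi\|^2_{H^1}+U_N$. We use two known facts (see also Appendix \ref{app:facts}).
\begin{itemize}
\item[(F1)] \emph{The measure} \cite{Simon,DPD}. For all $p<\infty$ and $s>0$ we have $U_N\to U$ and $e^{-U_N}\to e^{-U}$ in $L^p(\gamma)$, and $\wick{P'(\Pi_N\phi)}\to\wick{P'(\phi)}$ in $L^p(\gamma;H^{-s})$. Hence $R_N\to R>0$, and $\mu:=R\gamma$ is the $P(\Phi)_2$ measure. The function $U$ is a polynomial in each coordinate $\phi_\ell$, with $\partial_\ell U=g\langle\wick{P'(\phi)},e_\ell\rangle$. The marginal of $\mu$ on each $E_m$ has a smooth positive density.
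\item[(F2)] \emph{The dynamics} \cite{GKOT,ORT,To2}. Let $\vec\mu$ be the product of $\mu$ and the white noise measure, and let $(\phi_0,v_0)$ have law $\vec\mu$. The Langevin dynamics on $E_N\times E_N$ with potential $V_N$, noise $\Pi_N\xi$ and data $(\Pi_N\phi_0,\Pi_Nv_0)$ converges at each time in probability, as a pair of distributions, to the solution $(\phi,\partial_t\phi)$ of \eqref{SNLW}. This solution defines a Markov semigroup $S_t$ with invariant measure $\vec\mu$.
\end{itemize}
A function of $\phi$ is \emph{cylindrical} if it has the form $f(\Pi_m\phi)$ with $f\in C_b^\infty(E_m)$. The Poincar\'e constant $\lambda_L\ge0$ is the largest number such that
\begin{equation}\label{PI}
\lambda_L\Var_\mu(f)\le\mu(|\nabla f|^2)\qquad\text{for all cylindrical }f .
\end{equation}

Our main result is the exponential decay of $S_t$.
\begin{theorem}\label{Main}
Let Assumption \ref{A:P} hold. Then $\lambda_L>0$, and for all $f\in L^2(\vec\mu)$ and $t\ge0$,
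\begin{equation}\label{decay}
\|S_tf-\vec\mu(f)\|_{L^2(\vec\mu)}\le2e^{-\kappa_Lt}\,\|f-\vec\mu(f)\|_{L^2(\vec\mu)},\qquad \kappa_L:=c_0\,\frac{\nu}{1+\nu^2}\,\frac{\lambda_L}{1+\lambda_L}.
\end{equation}
Moreover, $\lambda_L\ge1-C_0\,g$. The constants $c_0,C_0>0$ depend only on $P$.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item The adjoint of $S_t$ satisfies the same estimate. So if the initial law has a density in $L^2(\vec\mu)$, the law at time $t$ converges exponentially in the $\chi^2$-divergence, and hence in total variation.
\item No smallness, convexity or symmetry of $P$ is assumed. In particular, \eqref{decay} holds with $c_0$ independent of $L$ also when the model on the plane is critical or has several phases.
\item The theorem concerns $L^2(\vec\mu)$. It makes no statement about initial laws that are singular with respect to $\vec\mu$, nor about three space dimensions.
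\end{enumerate}
\end{remark}

The dependence on the volume in \eqref{decay} is sharp. Let $t_L$ be the infimum of the times at which the norm of $f\mapsto S_tf-\vec\mu(f)$ on $L^2(\vec\mu)$ is at most $\frac12$.
\begin{proposition}\label{sharp}
Under Assumption \ref{A:P},
\[
\frac{\nu}{2\lambda_L}\le t_L\le C\Big(\nu+\frac1\nu\Big)\Big(1+\frac1{\lambda_L}\Big).
\]
\end{proposition}

To pass to the plane, we view fields on $\T_L$ as periodic distributions on $\R^2$. Let $\Phi^L_t=(\phi,\partial_t\phi)(t)$ be the stationary solution on $\T_L$. We call a process $(\Phi_t)$ in $\mathcal D'(\R^2)^2$ an \emph{infinite volume limit} if, along some sequence $L\to\infty$, the pair $(\Phi^L_0,\Phi^L_t)$ converges in law to $(\Phi_0,\Phi_t)$ for every $t$. The dynamics on the plane is constructed in \cite{OTWZ} by a limit of this kind.

\begin{corollary}\label{Cor}
Fix $P$, $g$ and $\nu$. Then $\sup_Lt_L<\infty$ if and only if $\inf_L\lambda_L>0$. In this case $\kappa:=\inf_L\kappa_L>0$, and every infinite volume limit satisfies
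\begin{equation}\label{plane}
\big|\operatorname{Cov}\big(\psi(\Phi_0),f(\Phi_t)\big)\big|\le2e^{-\kappa t}\sqrt{\Var\psi(\Phi_0)\,\Var f(\Phi_0)}
\end{equation}
for all square integrable observables $\psi$, $f$ and all $t\geq0$.
\end{corollary}

\begin{example}
$a)$ \emph{Weak coupling.} For any $P$ and $g\le1/(2C_0)$, Theorem \ref{Main} gives $\lambda_L\ge\frac12$ for all $L$. Thus \eqref{plane} holds with $\kappa\ge c\nu/(1+\nu^2)$.

$b)$ \emph{The $\Phi^4_2$ model up to the critical point.} Let $P(s)=p_4s^4+p_2s^2$ with $p_4>0$, $p_2\in\R$, and let $\mathcal X_L:=L^{-2}\mu(\langle\phi,1\rangle^2)$ be the susceptibility. Testing \eqref{PI} with truncations of $\langle\phi,1\rangle$ gives $\lambda_L\le1/\mathcal X_L$. Conversely, by \cite[Theorem 1.1]{BD}, the lattice approximations of $\mu$ satisfy a logarithmic Sobolev inequality for the $L^2$-gradient, with a constant that depends only on $gP$ and on an upper bound for their susceptibility. This implies a Poincar\'e inequality. It passes to $\mu$, since the lattice measures converge to $\mu$ together with their moments \cite{Simon}. Therefore
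\[
\sup_Lt_L<\infty\quad\Longleftrightarrow\quad\sup_L\mathcal X_L<\infty ,
\]
and \eqref{plane} holds in the whole region of bounded susceptibility.
\end{example}

\begin{remark}
The proof draws on the following earlier ideas.
\begin{enumerate}
\item The functional of Section 3 is due to Dolbeault, Mouhot and Schmeiser \cite{DMS}. Bochner's formula is used for the same purpose in \cite{CLW,BFLS,FLL}. Unbounded Hessians are absorbed by weighted Poincar\'e inequalities in \cite{Vil}, and by a logarithmic Sobolev inequality in \cite{BFLS}, in both cases with constants that grow with the dimension. Lower bounds on relaxation times in terms of the overdamped spectral gap appear in \cite{EL}.
\item Writing the field as a free field plus a regular remainder goes back to \cite{DPD}, and our product estimates are of the type used in \cite{BG}. Weighted energy estimates for the remainder appear in \cite{MW}, and for stationary couplings in \cite{GH}. Splitting at a field-dependent frequency is in the spirit of Nelson's bound \cite{Simon}. Approximation by conditional expectations, as in Section 5.1, is used in \cite{RZ}.
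\end{enumerate}
The new ingredient is the matrix $M$ and its uniform estimate, Proposition \ref{prop:M}.
\end{remark}

\section{A modified entropy method with a state-dependent shift}

Let $V\in C^\infty(\R^n)$ tend to $+\infty$ at infinity, with $e^{-V}$ integrable. In this section, $\langle\cdot,\cdot\rangle$, $\|\cdot\|$ and adjoints refer to the probability measure proportional to $e^{-V(x)-|v|^2/2}dxdv$. Matrices carry the Frobenius norm. Densities with respect to this measure evolve under the Langevin dynamics by the kinetic Fokker-Planck equation
\begin{equation}\label{KFP}
\partial_th=-Th-\nu\nabla_v^*\nabla_vh,\qquad T:=v\cdot\nabla_x-\nabla V\cdot\nabla_v .
\end{equation}
The operator $T$ is antisymmetric. The space $C_c^\infty$ is a core for the generator of \eqref{KFP}, and also for the self-adjoint operator $\cN:=\nabla_x^*\nabla_x=-\Delta_x+\nabla V\cdot\nabla_x$ on functions of $x$ \cite{HN}. Let $\lambda\ge0$ be the spectral gap of $\cN$.

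\begin{assumption}\label{A:M}
There are constants $\alpha,K\ge0$ and a continuous symmetric matrix function $M(x)$ such that
\begin{align}
\nabla^2V(x)+M(x)&\ge\alpha I&&\text{for all }x\in\R^n,\label{M1}\\
\langle Y,MY\rangle&\le\tfrac12\|\nabla Y\|^2+K\|Y\|^2&&\text{for all }Y\in C_c^\infty(\R^n;\R^n).\label{M2}
\end{align}
\end{assumption}
For a constant matrix $M$, this is a lower bound on the Hessian.

\begin{lemma}\label{Bochner}
Under Assumption \ref{A:M}, every $f$ in the domain of $\cN$ satisfies
\[
\tfrac12\|\nabla^2f\|^2\le\|\cN f\|^2+(K-\alpha)\|\nabla f\|^2 .
\]
In particular, $\lambda\ge\alpha-K$.
\end{lemma}
\begin{proof}
For $f\in C_c^\infty$, Bochner's formula reads $\|\cN f\|^2=\|\nabla^2f\|^2+\langle\nabla f,\nabla^2V\,\nabla f\rangle$. We insert \eqref{M1}, and then \eqref{M2} with $Y=\nabla f$. The inequality extends to the domain by closure. It implies $\cN^2\ge(\alpha-K)\cN$, and the kernel of $\cN$ consists of the constants.
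\end{proof}

Let $\bar h(x)$ be the Gaussian average of $h$ over $v$, and let $j:=\overline{vh}=\overline{\nabla_vh}$. We use the functional
\begin{equation}\label{functional}
\mathcal H(h):=\|h\|^2+\delta\Psi(h),\qquad\Psi(h):=\big\langle\nabla_x(1+\cN)^{-1}\bar h,\ j\big\rangle .
\end{equation}
Formally, $\Psi(h)=\langle\overline{\nabla_xh},(1+\cN+\nabla^2V)^{-1}\overline{\nabla_vh}\rangle$. So $\Psi$ is the mixed term of a Fisher information whose weight is built from the Hessian.

\begin{theorem}\label{finite}
Let $h(t)$ solve \eqref{KFP}, where $h_0\in L^2$ has mean zero.
\begin{enumerate}
\item[(a)] Under Assumption \ref{A:M},
\[
\|h(t)\|\le2\exp\Big(-\frac{\nu}{5(5+4K+\nu^2)}\,\frac{\lambda}{1+\lambda}\,t\Big)\|h_0\| .
\]
\item[(b)] If $h_0\in C_b^\infty$ depends only on $x$, then $\langle h_0,h(t)\rangle\ge\|h_0\|^2-\sqrt{t/(2\nu)}\,\|\nabla h_0\|\,\|h_0\|$.
\end{enumerate}
\end{theorem}
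\begin{proof}
Let $r:=h-\bar h$, so that $\|j\|\le\|r\|$. The Gaussian Poincar\'e inequality in $v$, and averaging \eqref{KFP} over $v$, give
\begin{equation}\label{basic}
\frac d{dt}\|h\|^2=-2\nu\|\nabla_vh\|^2\le-2\nu\|r\|^2,\qquad\partial_t\bar h=\nabla_x^*j .
\end{equation}

$(a)$ Put $f:=(1+\cN)^{-1}\bar h$ and $\Lambda:=\lambda/(1+\lambda)$. By the spectral theorem, $\|\nabla f\|\le\frac12\|\bar h\|$, so $|\Psi(h)|\le\frac14\|h\|^2$. Likewise,
\[
q^2:=\langle\cN f,\bar h\rangle=\|\cN f\|^2+\|\nabla f\|^2\ge\Lambda\|\bar h\|^2 .
\]
Since $\mathcal H$ is a bounded quadratic form, it suffices to estimate its derivative along \eqref{KFP} at functions $h\in\R+C_c^\infty$ of mean zero. For these, the integrations by parts below are justified. We have
\[
T(v\cdot\nabla f)=\big(v^T\nabla^2f\,v-\Delta f\big)-\cN f .
\]
The term in parentheses has zero average in $v$. Its squared norm is $2\|\nabla^2f\|^2$, which is at most $4(1+K)q^2$ by Lemma \ref{Bochner}. Hence
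\begin{align*}
\frac d{dt}\Psi(h)&=\langle\nabla(1+\cN)^{-1}\nabla^*j,j\rangle+\langle T(v\cdot\nabla f),h\rangle-\nu\langle\nabla f,j\rangle\\
&\le\|r\|^2-q^2+\big(2\sqrt{1+K}+\nu\big)q\|r\|\le-\tfrac12q^2+(5+4K+\nu^2)\|r\|^2 .
\end{align*}
We choose $\delta:=\nu/(5+4K+\nu^2)\le\min\{\frac14,\nu\}$. Then $\frac{15}{16}\|h\|^2\le\mathcal H(h)\le\frac{17}{16}\|h\|^2$ and
\[
\frac d{dt}\mathcal H(h)\le-\nu\|r\|^2-\frac\delta2q^2\le-\frac{\delta\Lambda}2\|h\|^2\le-\frac{2\delta\Lambda}5\mathcal H(h).
\]
Gr\"onwall's lemma gives the claim.

$(b)$ By \eqref{basic}, $\frac d{dt}\langle h_0,h\rangle=\langle\nabla h_0,j\rangle\ge-\|\nabla h_0\|\|r\|$ and $\int_0^\infty\|r\|^2dt\le\|h_0\|^2/(2\nu)$. We conclude by the Cauchy-Schwarz inequality in time.
\end{proof}

\section{The choice of the matrix \texorpdfstring{$M$}{M}}

We now verify Assumption \ref{A:M} for $V_N$ on $E_N$. The Hessian is the quadratic form
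\[
\langle y,\nabla^2V_N(\phi)y\rangle=\|y\|_{H^1}^2+g\int_{\T_L}\wick{P''(\phi)}y^2dx,\qquad y\in E_N .
\]
From now on $\langle\cdot,\cdot\rangle$ is the scalar product of $L^2(\T_L)$, and functions on $\T_L$ are extended periodically to $\R^2$. Let $B_z$ be the disc of radius $2$ around $z$. Fix a smooth $\chi\ge0$ with support in the unit disc and $\int\chi=1$, and put $\chi_z:=\chi(\cdot-z)$. Every periodic function $G$ satisfies
\begin{equation}\label{partition}
\int_{\T_L}\int_{\R^2}\chi_zG\,dx\,dz=\int_{\T_L}\frac1{4\pi}\int_{B_z}G\,dx\,dz=\int_{\T_L}G\,dx .
\end{equation}

For $\phi\in E_N$, let $a_z(\phi)$ be the smallest $a\ge0$ such that
\begin{equation}\label{def:a}
-\int\chi_z\wick{P''(\phi)}y^2dx\le\frac1{4\pi}\int_{B_z}\big(|\nabla y|^2+(1+a)y^2\big)dx\qquad\text{for all }y\in H^1(B_z).
\end{equation}
This number is finite and continuous in $(z,\phi)$. We define the symmetric matrix $M(\phi)$ on $E_N$ by
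\begin{equation}\label{def:M}
\langle y,M(\phi)y\rangle:=g\int_{\T_L}a_z(\phi)\Big(\frac1{4\pi}\int_{B_z}y^2dx\Big)dz .
\end{equation}
Integrating \eqref{def:a} over $z$ and using \eqref{partition}, we obtain \eqref{M1} in the form
\begin{equation}\label{M1N}
\nabla^2V_N(\phi)+M(\phi)\ge(1-g)I .
\end{equation}
The rest of this section proves \eqref{M2}.

We shall write $\phi=X+w$ with $X,w\in E_N$. Fix $\tilde\chi\in C_c^\infty(\R^2)$ equal to $1$ on the unit disc, and define, with Besov norms on $\R^2$,
\[
Z_z=Z_z(X):=1+\sum_{j=1}^{2k}\big\|\tilde\chi(\cdot-z)\wick{X^j}\big\|_{B^{-\eta}_{\infty,\infty}},\qquad\eta:=\frac1{16k^2}.
\]
Let $\gamma_N$ be the marginal of $\gamma$ on $E_N$. If $X$ has law $\gamma_N$, then (see Appendix \ref{app:Z})
\begin{equation}\label{moments}
\sup_{N,L,z}\E Z_z^p<\infty\qquad\text{for all }p<\infty .
\end{equation}

Although $P''$ has degree $2k-2$, the shift $a_z$ grows slowly in $w$, because only the negative part of the Hessian matters.
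\begin{lemma}\label{lem:a}
For all $X,w\in E_N$ and all $z$,
\[
a_z(X+w)^2\le C\big(Z_z^{16k}+\|w\|^2_{H^1(B_z)}\big).
\]
\end{lemma}
\begin{proof}
Let $\omega:=1+\|w\|_{H^1(B_z)}$ and $m\ge1$. With a smooth Fourier cutoff at frequency $m$, we split $\tilde\chi(\cdot-z)\wick{X^j}=W_j'+W_j''$, where
\[
\|W_j'\|_{L^\infty}\le Cm^\eta Z_z,\qquad\|W''_j\|_{B^{-3/4}_{\infty,\infty}}\le Cm^{-1/2}Z_z .
\]
We insert this into \eqref{binom} with $Q=P''$. The low frequencies are controlled pointwise by the leading term of $P''$:
\[
P''(w)+\sum_{j\ge1}\frac{W_j'}{j!}P^{(j+2)}(w)\ge cw^{2k-2}-Cm^\eta Z_z(1+|w|)^{2k-3}\ge-C(m^\eta Z_z)^{2k}.
\]
For the high frequencies we use $H^1(B_z)\subset L^p(B_z)$ for all $p<\infty$. With H\"older's inequality, this gives
\[
\|\chi_zy^2P^{(j+2)}(w)\|_{W^{1,1}}\le C\omega^{2k}\|y\|^2_{H^1(B_z)} .
\]
Since $W^{1,1}\subset B^{3/4}_{1,1}$, duality yields
\[
\sum_{j\ge1}\Big|\int W_j''\,\chi_zy^2P^{(j+2)}(w)\,dx\Big|\le Cm^{-1/2}Z_z\omega^{2k}\|y\|^2_{H^1(B_z)} .
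\]
We choose $m:=C'(Z_z\omega^{2k})^2$, with $C'$ so large that the right hand side is at most $\frac1{4\pi}\|y\|_{H^1(B_z)}^2$. Then \eqref{def:a} shows that
\[
a_z\le C(m^\eta Z_z)^{2k}\le CZ_z^{4k}\omega^{8k^2\eta}=CZ_z^{4k}\omega^{1/2}.
\]
Squaring and using Young's inequality completes the proof.
\end{proof}

\begin{lemma}\label{lem:coercive}
Let $\rho>0$ be a smooth function on $\T_L$ with $|\nabla\rho|\le\rho/2$. For all $X,w\in E_N$,
\begin{align}
g\int\rho\,w\wick{P'(X+w)}dx&\ge cg\int\rho\,w^{2k}dx-\frac14\int\rho|\nabla w|^2dx-C\int\rho(z)Z_z^{4k}dz,\label{coercive}\\
U_N(X+w)&\le C\int\big(|\nabla w|^2+gw^{2k}\big)dx+C\int Z_z^{4k}dz,\label{Uupper}
\end{align}
where all integrals are over $\T_L$.
\end{lemma}
\begin{proof}
Let $Q$ be a fixed polynomial of degree at most $2k-1$. Let $\zeta$ be supported in the unit disc around $z$, with $\|\zeta\|_{C^1}\le C$. Put $\theta:=\frac1{2k}$ and $J_z:=1+\int_{B_z}(|\nabla w|^2+w^{2k})dx$. We have
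\[
|Q(s)-Q(s')|\le C(1+|s|+|s'|)^{2k-1-\theta}|s-s'|^\theta,\qquad\frac{2k-1-\theta}{2k}+\frac\theta2\le1-\frac1{4k}.
\]
For $|\tau|\le1$, the $L^2$-norm of $w(\cdot+\tau)-w$ on the support of $\zeta$ is at most $|\tau|J_z^{1/2}$. By H\"older's inequality, $\psi:=\zeta Q(w)$ therefore satisfies
\[
\|\psi\|_{L^1}+\sup_{0<|\tau|\le1}|\tau|^{-\theta}\|\psi(\cdot+\tau)-\psi\|_{L^1}\le CJ_z^{1-1/(4k)} .
\]
The left hand side is the norm of $B^\theta_{1,\infty}$, which embeds into $B^\eta_{1,1}$ because $\eta<\theta$. Hence, for $1\le j\le2k$ and every $\varepsilon>0$,
\begin{equation}\label{product}
\Big|\int\zeta\wick{X^j}Q(w)\,dx\Big|\le CZ_zJ_z^{1-1/(4k)}\le\varepsilon J_z+C_\varepsilon Z_z^{4k}.
\end{equation}
We take $\zeta=\chi_z\rho/\rho(z)$, multiply by $\rho(z)$ and integrate over $z$. Since $\rho$ is comparable to $\rho(z)$ on $B_z$, \eqref{partition} gives
\[
\Big|\int\rho\wick{X^j}Q(w)\,dx\Big|\le C\varepsilon\int\rho\big(|\nabla w|^2+w^{2k}\big)dx+C_\varepsilon\int\rho(z)Z_z^{4k}dz .
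\]
By \eqref{binom}, the difference $w\wick{P'(X+w)}-wP'(w)$ is a sum of such terms $\wick{X^j}Q(w)$. So is $\wick{P(X+w)}-P(w)$. As $wP'(w)\ge cw^{2k}-C$ and $g\le1$, a small $\varepsilon$ gives \eqref{coercive}. The choice $\rho=1$ gives \eqref{Uupper}.
\end{proof}

Next we estimate $a_z$ under an arbitrary perturbation $F^2\mu_N$ of the Gibbs measure. We write $\|F\|_*^2:=\mu_N(F^2+|\nabla F|^2)$.
\begin{lemma}\label{lem:apriori}
Let $F\colon E_N\to\R$ be Lipschitz, and constant outside a compact set. Then, for all $z$,
\begin{align}
\mu_N(a_z^2F^2)&\le C_L\|F\|_*^2,\label{global}\\
\mu_N(a_z^2F^2)&\le C\|F\|_*^2+C_LN^{-1/2}\|F\|_\infty\|F\|_* .\label{local}
\end{align}
If $\mu_N(F^2)=1$, then for all $b>1$,
\begin{equation}\label{tail}
\mu_N\big(F^2\mathbf 1_{|F|>b}\big)\le\frac{C_L}{\log b}\|F\|_*^2 .
\end{equation}
\end{lemma}
\begin{proof}
By mollifying $F$ and passing to $(F^2+\varepsilon)^{1/2}$, we may assume that $F$ is smooth and positive. By homogeneity we may assume $\mu_N(F^2)=1$. Let $\mu^F$ be the probability measure $F^2\mu_N$ on $E_N$, and let $u:=2\nabla\log F$. Then
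\[
\mu^F(|u|^2)=4\mu_N(|\nabla F|^2),\qquad\nabla\log\frac{d\mu^F}{d\gamma_N}=u-\nabla U_N,\qquad\nabla U_N(\phi)=g\Pi_N\wick{P'(\phi)} .
\]
We use two different couplings $(\phi,X)$ of $\mu^F$ and $\gamma_N$. In both we set $w:=\phi-X$.

\subsubsection*{Step 1, a transport coupling:}
Take the optimal coupling for the cost $\|w\|_{H^1}^2$. The relative entropy with respect to $\gamma_N$ is $1$-convex along the corresponding displacement interpolation. This gives the inequality underlying the HWI inequality \cite{OV,CE}:
\[
\Ent(\mu^F|\gamma_N)+\tfrac12\E\|w\|^2_{H^1}\le\E\langle u(\phi)-\nabla U_N(\phi),w\rangle .
\]
We insert \eqref{coercive} with $\rho=1$, the moment bound \eqref{moments}, and $\langle u,w\rangle\le\frac18\|w\|_{L^2}^2+2|u|^2$. This yields
\[
\Ent(\mu^F|\gamma_N)+\E\|w\|_{H^1}^2+g\,\E\int w^{2k}dx\le C_L\|F\|_*^2 .
\]
Lemma \ref{lem:a} now gives \eqref{global}. By \eqref{Uupper} and (F1),
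\[
\mu_N(F^2\log F^2)=\Ent(\mu^F|\gamma_N)+\E U_N(\phi)+\log\gamma(e^{-U_N})\le C_L\|F\|_*^2 .
\]
Since $F^2\log F^2\ge-1$, this implies \eqref{tail}.

\subsubsection*{Step 2, a synchronous coupling:}
Consider the diffusions on $E_N$
\[
d\phi_t=\big(-A\phi_t-\nabla U_N(\phi_t)+u(\phi_t)\big)dt+\sqrt2\,dB_t,\qquad dX_t=-AX_t\,dt+\sqrt2\,dB_t,
\]
driven by the same Brownian motion and started from their invariant measures $\mu^F$ and $\gamma_N$. For every symmetric matrix $\Theta$ on $E_N$, the difference $w_t$ satisfies
\[
\frac12\frac d{dt}\langle w_t,\Theta w_t\rangle=-\langle\Theta w_t,Aw_t+\nabla U_N(\phi_t)-u(\phi_t)\rangle .
\]
The laws of $\phi_t$ and $X_t$ are constant in time and have all moments. So $\E\langle w_t,\Theta w_t\rangle$ is bounded, the time averages of the joint laws are tight, and the right hand side is uniformly integrable. Any limit point of these averages is thus a coupling with
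\begin{equation}\label{stationary}
\E\langle\Theta w,Aw+\nabla U_N(\phi)-u(\phi)\rangle=0\qquad\text{for all symmetric }\Theta .
\end{equation}
With $\Theta=I$ we find, as in Step 1, that $\E\|w\|_{H^1}^2\le C_L\|F\|_*^2$.

\subsubsection*{Step 3, localization:}
We keep the coupling of Step 2. Let $\rho$ be the $L$-periodization of $x\mapsto\exp(-\frac12\sqrt{1+|x-z|^2})$. Since $L\ge1$,
\[
|\nabla\rho|\le\frac\rho2,\qquad\|\rho\|_\infty+\int_{\T_L}\rho\,dx\le C,\qquad\|w\|^2_{H^1(B_z)}\le C\int_{\T_L}\rho\big(|\nabla w|^2+w^2\big)dx .
\]
For $\Theta w:=\Pi_N(\rho w)$, identity \eqref{stationary} becomes
\begin{equation}\label{weighted}
\E\int_{\T_L}\rho\,w\big(Aw+g\wick{P'(\phi)}-u\big)dx=g\,\E\big\langle(1-\Pi_N)(\rho w),\wick{P'(\phi)}\big\rangle .
\end{equation}
We have $\|(1-\Pi_N)(\rho w)\|_{H^{1/2}}\le CN^{-1/2}\|w\|_{H^1}$. By (F1),
\[
\E\|\wick{P'(\phi)}\|^2_{H^{-1/2}}\le\|F\|_\infty^2\,\mu_N\big(\|\wick{P'(\Pi_N\phi)}\|_{H^{-1/2}}^2\big)\le C_L\|F\|^2_\infty .
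\]
By Step 2, the right hand side of \eqref{weighted} is thus at most $C_LN^{-1/2}\|F\|_\infty\|F\|_*$. On the left hand side we use \eqref{coercive}, \eqref{moments} and
\[
\int\rho\,wAw\,dx\ge\frac34\int\rho\big(|\nabla w|^2+w^2\big)dx,\qquad\int\rho\,wu\,dx\le\frac14\int\rho\,w^2dx+C|u|^2 .
\]
We obtain $\E\|w\|^2_{H^1(B_z)}\le C\|F\|_*^2+C_LN^{-1/2}\|F\|_\infty\|F\|_*$. Lemma \ref{lem:a} and \eqref{moments} now give \eqref{local}.
\end{proof}

\begin{proposition}\label{prop:M}
There is a constant $K_0$, depending only on $P$, with the following property. For all $N\ge N_0(P,g,L)$, the potential $V_N$ and the matrix \eqref{def:M} satisfy Assumption \ref{A:M} with $\alpha=1-g$ and $K=gK_0$.
\end{proposition}
\begin{proof}
Let $F\in C_c^\infty(E_N)$ with $\mu_N(F^2)=1$. Put $b:=N^{1/4}$ and $F_b:=\min\{|F|,b\}$. Then $\|F_b\|_*\le\|F\|_*$ and $\|F\|_*\ge1$. The Cauchy-Schwarz inequality and Lemma \ref{lem:apriori} give
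\begin{align*}
\mu_N(a_zF^2)&\le\mu_N(a_z^2F_b^2)^{1/2}+\mu_N(a_z^2F^2)^{1/2}\mu_N\big(F^2\mathbf 1_{|F|>b}\big)^{1/2}\\
&\le\big(C+C_LN^{-1/4}\big)^{1/2}\|F\|_*+C_L(\log N)^{-1/2}\|F\|_*^2 .
\end{align*}
For large $N$, this is at most $(C+1)^{1/2}\|F\|_*+\frac14\|F\|_*^2\le\frac12\|F\|_*^2+C+1$. With $K_0:=C+2$, homogeneity yields
\begin{equation}\label{scalar}
\mu_N(a_zF^2)\le\tfrac12\mu_N(|\nabla F|^2)+K_0\,\mu_N(F^2)\qquad\text{for all }F\in C_c^\infty(E_N)\text{ and all }z .
\end{equation}
Let $D_z\ge0$ be the matrix of the quadratic form $y\mapsto\frac1{4\pi}\int_{B_z}y^2dx$ on $E_N$. Then $M=g\int a_zD_z\,dz$, and $\int D_z\,dz=I$ by \eqref{partition}. Let $Y\in C_c^\infty(E_N;E_N)$. We apply \eqref{scalar} to each component of $D_z^{1/2}Y$ and sum:
\[
\mu_N\big(a_z\langle Y,D_zY\rangle\big)\le\frac12\sum_{|\ell|\le N}\mu_N\big(\langle\partial_\ell Y,D_z\partial_\ell Y\rangle\big)+K_0\,\mu_N\big(\langle Y,D_zY\rangle\big).
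\]
Integrating over $z$ and multiplying by $g\le1$ gives \eqref{M2}. Inequality \eqref{M1} is \eqref{M1N}.
\end{proof}

\section{Proofs}

\subsection{Convergence of the Poincar\'e constants}

Let $\lambda_{L,N}$ be the spectral gap of $\cN$ for the potential $V_N$ on $E_N$.
\begin{lemma}\label{lem:gap}
We have $\lambda_{L,N}\to\lambda_L$ as $N\to\infty$, and $\lambda_L>0$.
\end{lemma}
\begin{proof}
Testing with a fixed cylindrical function and using (F1) gives $\limsup\lambda_{L,N}\le\lambda_L$. Let $\lambda_*:=\liminf\lambda_{L,N}$. We have to show $\lambda_L\le\lambda_*$ and $\lambda_*>0$. We pass to subsequences without relabeling.

Choose $f_N\in\R+C_c^\infty(E_N)$ with $\mu_N(f_N)=0$, $\mu_N(f_N^2)=1$ and $\mu_N(|\nabla f_N|^2)\to\lambda_*$. Fix $\varepsilon\in(0,1)$. By \eqref{tail}, we can truncate $f_N$ at levels $\pm b$, with $b$ independent of $N$, so that the new functions satisfy
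\[
|f_N|\le b,\qquad\Var_{\mu_N}(f_N)\ge1-\varepsilon,\qquad\limsup\mu_N(|\nabla f_N|^2)\le\lambda_* .
\]
In this proof, $C$ may depend on $L$, $g$ and $b$.

\subsubsection*{Step 1, compactness:}
Let $\vartheta\colon\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For $s\ge0$ put $f_{N,s}:=\vartheta(U_N-s)f_N$. On the support of this function we have $R_N\ge e^{-s}/C$. Moreover $\nabla U_N$ is bounded in $L^2(\gamma;H^{-1/2})$. Therefore
\[
\gamma\big(\|\nabla f_{N,s}\|^2_{H^{-1/2}}\big)\le Ce^s .
\]
Under $\gamma$, the coordinate $\phi_\ell$ has variance $(1+|\ell|^2)^{-1}$. The Gaussian Poincar\'e inequality in the coordinates $|\ell|>m$ gives
\begin{equation}\label{highmodes}
\|f_{N,s}-\gamma(f_{N,s}|\cF_m)\|^2_{L^2(\gamma)}\le\gamma\big(\|(1-\Pi_m)\nabla f_{N,s}\|^2_{H^{-1}}\big)\le Ce^s/m .
\end{equation}
For fixed $m$ and $s$, the functions $\gamma(f_{N,s}|\cF_m)$ are bounded in $H^1(\gamma_m)$, which embeds compactly into $L^2(\gamma_m)$. Hence $(f_{N,s})_N$ is precompact in $L^2(\gamma)$ for each $s$. Since $\gamma(U_N>s)\le C/s$, we may assume that $f_N\to f$ in $\gamma$-probability. Then $|f|\le b$ and $\Var_\mu(f)\ge1-\varepsilon$.

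Next, $\mu_N(U_N>s)\le Ce^{-s}$, and $R_N$ is bounded in $L^2(\gamma)$. So \eqref{highmodes} with $e^s=m^{1/3}$ yields
\[
\|f_N-\gamma(f_{N,s}|\cF_m)\|_{L^1(\mu_N)}\le Cm^{-1/3}.
\]
All these functions are bounded by $b$. Letting $N\to\infty$, we see that the distance in $L^1(\mu)$ from $f$ to the $\cF_m$-measurable functions is at most $Cm^{-1/3}$. Thus $F_m:=\mu(f|\cF_m)$ satisfies $\|f-F_m\|_{L^1(\mu)}\le Cm^{-1/3}$, and by boundedness
\begin{equation}\label{rate}
\|f-F_m\|_{L^4(\mu)}\le Cm^{-1/12}.
\end{equation}

\subsubsection*{Step 2, the inequality $\lambda_L\le\lambda_*$:}
We may assume that $\sqrt{R_N}\,\nabla f_N$ converges weakly in $L^2(\gamma;L^2(\T_L))$. We write the limit as $\sqrt R\,G$, so that $\mu(|G|^2)\le\lambda_*$. Let $\beta:=A\phi+g\wick{P'(\phi)}$. Integrating by parts under $\mu_N$ and passing to the limit with (F1), we get
\begin{equation}\label{ibp}
\mu(\psi\,G_\ell)=\mu\big(f(\psi\beta_\ell-\partial_\ell\psi)\big),\qquad0=\mu(\psi\beta_\ell-\partial_\ell\psi)
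\end{equation}
for all $\ell$ and all cylindrical $\psi$. The second identity shows that the smooth positive density of $\mu$ on $E_m$ has logarithmic gradient $-\mu(\Pi_m\beta|\cF_m)$. The first one then shows that $F_m$ has the weak gradient
\[
\nabla F_m=\mu(\Pi_mG\,|\,\cF_m)-\mu\big((f-F_m)\Pi_m\beta\,\big|\,\cF_m\big).
\]
The part $\Pi_mA\phi$ of $\Pi_m\beta$ is $\cF_m$-measurable, so it does not contribute to the last term. For the other part we use
\[
\|\Pi_m\wick{P'(\phi)}\|_{L^2}\le Cm^{1/24}\|\wick{P'(\phi)}\|_{H^{-1/24}},
\]
where the last norm lies in $L^4(\mu)$. Together with \eqref{rate}, this gives
\[
\|\nabla F_m\|_{L^2(\mu)}\le\sqrt{\lambda_*}+Cm^{-1/24}.
\]
The function $F_m$ is bounded, and the density on $E_m$ is continuous and positive. So \eqref{PI} extends to $F_m$ by cutting off and mollifying. As $m\to\infty$ we obtain $\lambda_L(1-\varepsilon)\le\lambda_*$, and $\varepsilon$ was arbitrary.

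\subsubsection*{Step 3, positivity:}
Suppose that $\lambda_*=0$, so that $G=0$. Fix $\ell$. Conditionally on the other coordinates, $\phi_\ell$ has a smooth positive density under $\mu$, with logarithmic derivative $-\beta_\ell$. In \eqref{ibp}, take for $\psi$ the product of a function of $\phi_\ell$ and a function of other coordinates. This shows that $f$ does not depend on $\phi_\ell$. Since $\ell$ is arbitrary and $\mu$ is equivalent to the product measure $\gamma$, the function $f$ is constant. This contradicts $\Var_\mu(f)\ge1-\varepsilon$.
\end{proof}

\subsection{Proof of Theorem \ref{Main}}
\begin{proof}
Positivity of $\lambda_L$ is part of Lemma \ref{lem:gap}. For $N\ge N_0$, Proposition \ref{prop:M} and Lemma \ref{Bochner} give $\lambda_{L,N}\ge1-(1+K_0)g$. In the limit we get $\lambda_L\ge1-C_0g$ with $C_0:=1+K_0$.

Let $S_t^N$ and $\vec\mu_N$ be the semigroup and the invariant measure of the Langevin dynamics on $E_N\times E_N$. Let $f$ and $\psi$ be bounded continuous functions of finitely many Fourier coefficients of $(\phi,v)$. Equation \eqref{KFP} describes the adjoint of $S^N_t$. So for large $N$, Proposition \ref{prop:M} and Theorem \ref{finite}$(a)$ give
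\[
\big|\operatorname{Cov}_{\vec\mu_N}(\psi,S^N_tf)\big|\le2\exp\Big(-\frac{c_0\nu}{1+\nu^2}\,\frac{\lambda_{L,N}}{1+\lambda_{L,N}}\,t\Big)\sqrt{\Var_{\vec\mu_N}(\psi)\Var_{\vec\mu_N}(f)},
\]
where $c_0:=1/(25+20K_0)$. By (F1) and (F2), the covariance and the variances converge as $N\to\infty$. With Lemma \ref{lem:gap} we conclude that
\begin{equation}\label{cov}
\big|\operatorname{Cov}_{\vec\mu}(\psi,S_tf)\big|\le2e^{-\kappa_Lt}\sqrt{\Var_{\vec\mu}(\psi)\Var_{\vec\mu}(f)} .
\end{equation}
Such functions are dense in $L^2(\vec\mu)$, and $S_t$ is a contraction on this space. Hence \eqref{decay} follows.
\end{proof}

\subsection{Proof of Proposition \ref{sharp} and Corollary \ref{Cor}}
\begin{proof}[Proof of Proposition \ref{sharp}]
Estimate \eqref{decay} gives $t_L\le(\log4)/\kappa_L$, which is the upper bound. For the lower bound, let $f(\phi)$ be cylindrical. We apply Theorem \ref{finite}$(b)$ to $h_0=f-\mu_N(f)$ and let $N\to\infty$:
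\[
\operatorname{Cov}_{\vec\mu}(f,S_tf)\ge\Var_\mu(f)-\Big(\frac t{2\nu}\,\mu(|\nabla f|^2)\Var_\mu(f)\Big)^{1/2}.
\]
Optimizing over $f$, we see that the norm of $S_t-\vec\mu$ is at least $1-\sqrt{\lambda_Lt/(2\nu)}$. This exceeds $\frac12$ for $t<\nu/(2\lambda_L)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
The equivalence follows from Proposition \ref{sharp}. Let $\psi$ and $f$ be bounded continuous functions of finitely many pairings with test functions in $C_c^\infty(\R^2)$. By \eqref{decay}, inequality \eqref{plane} holds for each $\Phi^L$, and it is preserved under convergence in law. The variables $\Phi_0$ and $\Phi_t$ have the same law, and these functions are dense in the $L^2$-space of that law. This gives \eqref{plane} in general.
\end{proof}

\section{Appendix}

\subsection{Proof of the moment bound \eqref{moments}}\label{app:Z}
The argument is standard (cf.\ \cite{DPD,MW}); we check that it is uniform in $L$. Let $\Gamma$ be the Green function of $A$ on $\T_L$, and $\Gamma_N:=\Pi_N\Gamma$. For $L\ge1$,
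\[
0\le\Gamma(x)\le C\Big(1+\log_+\frac1{\operatorname{dist}(x,L\mathbb Z^2)}\Big).
\]
The covariance of $\wick{X^j}$ is $j!\,\Gamma_N^j$. The Fourier coefficients of $\Gamma_N^j$ are non-negative and bounded by those of $\Gamma^j$. Let $q>1$, and let $\psi$ be supported in the support of $\tilde\chi(\cdot-z)$. Young's inequality gives
\[
\E\Big|\int\wick{X^j}\psi\,dx\Big|^2\le j!\iint\psi(x)\psi(y)\Gamma(x-y)^jdxdy\le C_q\|\psi\|_{L^q}^2 .
\]
We take for $\psi$ the product of $\tilde\chi(\cdot-z)$ and the kernel of the Littlewood-Paley block $\Delta_i$ centered at $x$, and we choose $q$ close to $1$. By Gaussian hypercontractivity,
\[
\Big(\E\big|\Delta_i\big(\tilde\chi(\cdot-z)\wick{X^j}\big)(x)\big|^p\Big)^{1/p}\le C_p\,2^{i\eta/4}(1+|x-z|)^{-3}.
\]
Hence the $p$-th moment of the norm in $B^{-\eta/2}_{p,p}$ is bounded uniformly in $N$, $L$ and $z$. For $p\ge4/\eta$, this space embeds into $B^{-\eta}_{\infty,\infty}$.\qed

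\subsection{Comments on (F1) and (F2)}\label{app:facts}
The convergence statements in (F1) are Nelson's construction of the measure. By \eqref{binom}, $U(y+(1-\Pi_m)\phi)$ is a polynomial in $y\in E_m$ whose coefficients have all moments. Nelson's bound on the moments of $e^{-U(y+(1-\Pi_m)\phi)}$ holds locally uniformly in $y$. So one can differentiate under the integral, and the marginal density on $E_m$ is smooth and positive.

The references for (F2) fix particular values of $\nu$ and $L$, and some of them take $P$ to be a monomial. We recall the argument, which does not depend on these choices. Let $\phi^{\rm lin}$ solve \eqref{SNLW} with $g=0$, with the same data and noise. Under the Gaussian initial law it is stationary. Hence the Wick powers $W_j^N$ of $\Pi_N\phi^{\rm lin}$ converge in probability in $L^1([0,t];B^{-s/4}_{\infty,\infty})$ for every $s>0$.

Write the truncated solution as $\phi_N=\Pi_N\phi^{\rm lin}+w_N$. The linear energy estimate bounds $(w_N,\partial_tw_N)$ in $C([0,t];H^{1-s}\times H^{-s})$ by $\int_0^t\|\wick{P'(\phi_N)}\|_{H^{-s}}dt'$. Under the initial law $\vec\mu_N$, the expectation of this integral is bounded, by stationarity and (F1). Since $R_N\to R>0$, these norms are also bounded in probability under $\vec\mu$.

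For small $s$, the map
\[
(W,w)\mapsto P'(w)+\sum_{j\ge1}\frac1{j!}W_jP^{(j+1)}(w)
\]
takes $(B^{-s/4}_{\infty,\infty})^{2k-1}\times H^{1-s}$ into $H^{-s/2}$. It is affine in $W$, and Lipschitz in $w$ on bounded sets, with a constant that grows linearly in the norm of $W$. Moreover $1-\Pi_N$ tends to zero as an operator from $H^{-s/2}$ to $H^{-s}$. By Gr\"onwall's lemma, $(w_N,\partial_tw_N)$ is Cauchy in probability. Its limit is the unique solution of the limiting equation, which is how the solution of \eqref{SNLW} is defined.

\end{document}
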